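\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\leps}{\lessapprox}
\newcommand{\La}{\Lambda}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{On the endpoint form of Wolff's inequality for the cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Wolff's inequality for plate decompositions of the light cone in $\R^{d+1}$, $d\ge2$, holds without the loss $\delta^{-\eps}$ if and only if $p>2(d+1)/(d-1)$. In this range we remove the loss also from the $\ell^2$ decoupling inequalities of Bourgain and Demeter for cones and spheres. As a consequence, the local smoothing estimate for the wave equation holds for these $p$ with the endpoint Sobolev exponent.
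\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge2$, let $\delta>0$ be small, and let $\{\omega_k\}\subset S^{d-1}$ be $\sqrt\delta$-separated. For fixed $c,c'>0$ consider the plates
\[
\Pi_k^{(\delta)}=\Bigl\{(\tau,\xi)\in\R\times\R^d:\ 1\le\tau\le2,\ \bigl|\tau-|\xi|\bigr|\le c\delta,\ \Bigl|\frac{\xi}{|\xi|}-\omega_k\Bigr|\le c'\sqrt\delta\Bigr\},
\]
and put
\[
\alpha(p)=\frac{d-1}2-\frac dp,\qquad \beta(p)=\frac{d-1}4-\frac{d+1}{2p},\qquad q=\frac{2(d+1)}{d-1}.
\]
Wolff's inequality states that, if $\supp\widehat{f_k}\subset\Pi_k^{(\delta)}$, then
\begin{equation}\label{W}
\Bigl\|\sum_kf_k\Bigr\|_p\le C_\eps\,\delta^{-\alpha(p)-\eps}\Bigl(\sum_k\|f_k\|_p^p\Bigr)^{1/p}.
\end{equation}
It was proved for large $p$ and all $\eps>0$ by Wolff \cite{W} when $d=2$, and by \L aba and Wolff \cite{LW} when $d\ge3$. Garrig\'os and Seeger \cite{GS} lowered the exponents by means of bilinear restriction estimates. Bourgain and Demeter \cite{BD} then reached all $p\ge q$, by proving for $\eps>0$ the inequality
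\begin{equation}\label{BD}
\Bigl\|\sum_kf_k\Bigr\|_p\le C_\eps\,\delta^{-\beta(p)-\eps}\Bigl(\sum_k\|f_k\|_p^2\Bigr)^{1/2},
\end{equation}
which implies \eqref{W} by H\"older's inequality.

There remains the question whether one can take $\eps=0$. For the parabola the loss was reduced to a power of $\log\frac1\delta$ by Guth, Maldague and Wang \cite{GMW}. Recently Du \cite{Du} proved a lossless weak type bound for the parabola at $p=6$, and lossless decoupling for $2\le p<6$. In the special case of periodic exponential sums the loss can be removed above the critical exponent by arithmetic methods \cite{Bo,KV}. For the cone we know of no finite $p$ for which \eqref{W} had been proved with $\eps=0$. We determine all such $p$; see Table \ref{tab}.

\begin{table}[h]
\centering
\begin{tabular}{|c|l|l|l|}\hline
Dimension & \cite{GS}, $\eps>0$ & \cite{BD}, $\eps>0$ & Theorem \ref{main}, $\eps=0$\\ \hline
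$d=2$ & $p>63+1/3$ & $p\ge6$ & $p>6$\\ \hline
$d=3$ & $p>15$ & $p\ge4$ & $p>4$\\ \hline
$d=4$ & $p>7.28$ & $p\ge10/3$ & $p>10/3$\\ \hline
$d\ge5$ & $p>2+\frac{8d}{(d-3)(d+1)}$ & $p\ge2+\frac4{d-1}$ & $p>2+\frac4{d-1}$\\ \hline
\end{tabular}
\caption{Exponents for which \eqref{W} holds.}\label{tab}
\end{table}

\begin{theorem}\label{main}
Let $d\ge2$. If $q<p<\infty$, then \eqref{BD} and \eqref{W} hold with $\eps=0$. If $2\le p\le q$, then both fail with $\eps=0$; for $p=q$ the loss is at least a constant times $(\log\frac1\delta)^{1/q}$.
\end{theorem}

There is a corresponding result for the sphere.

\begin{theorem}\label{sphere}
Let $d\ge2$ and $q<p<\infty$. Then \eqref{BD} and \eqref{W} hold with $\eps=0$ for functions $f_k$ on $\R^d$ with $\widehat{f_k}$ supported in $\{\xi:||\xi|-1|\le c\delta,\ |\xi/|\xi|-\omega_k|\le c'\sqrt\delta\}$.
\end{theorem}

This follows on applying Theorem \ref{main} to $e^{it}\eta(\delta t)f_k(x)$, with $\widehat\eta\in C_c^\infty(0,1)$. For $d=2$ it should be compared with the stronger results of \cite{Du} on the parabola. Theorem \ref{main} also gives the endpoint of the local smoothing estimate in \cite[Corollary 1.3(i)]{GS}.

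\begin{corollary}\label{ls}
For $d\ge2$ and $q<p<\infty$,
\[
\Bigl(\int_1^2\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^d)}^p\,dt\Bigr)^{1/p}\lc\|f\|_{L^p_{\alpha(p)}(\R^d)}.
\]
\end{corollary}

This was proved by Heo, Nazarov and Seeger \cite{HNS} for $d\ge4$ and $p>2(d-1)/(d-3)$, and appears to be new otherwise. With an arbitrarily small loss of derivatives the estimate is known for all $p\ge2d/(d-1)$, by \cite{GWZ} for $d=2$ and by the recent preprint \cite{OAI} in general (see also \cite{Wa}). We do not use these results.

\medskip
\noindent{\it Remark.} We do not determine the size of the best constant at $p=q$. Nor do we treat $\ell^2$ decoupling with a constant independent of $\delta$ for $p<q$.
\medskip

Our approach is to estimate $\sum f_k$ on a union $E$ of unit cubes at the exponent $q$, with a loss $u^\eps$ instead of $\delta^{-\eps}$. Here $u$ is the number of cubes of $E$ in a typical wave packet. Such multiplicities occur in refined decoupling and related weighted estimates \cite{GIOW,CIW}, and the final summation in $u$ resembles \cite{HNS} and Tao's $\eps$-removal lemma \cite{T}.

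The main point is geometric. Given a point of $E$ and a direction, nearly null separated pairs of points matter only in boundedly many ranges of scales, each of size $u^{O(1)}$. On these ranges we use \eqref{BD}. On the arbitrarily long ranges between them we use an $L^2$ orthogonality argument. The ranges are located by a random construction (\S\ref{three}), the induction is carried out in \S\ref{four}, and the orthogonality is proved in \S\ref{five}. The examples and Corollary \ref{ls} are in \S\ref{six}.

\medskip
\noindent{\it Notation.} We write $\cM$ for the Hardy--Littlewood maximal operator and $\avg_\tau$ for the mean over $\tau$. Implicit constants never depend on $\delta$, on the functions, or on the set $E$ and the parameter $K$ below.

\section{The weighted estimate}\label{two}

Let $n=d-1$, so that $q=2(n+2)/n$. For $z=(v,x,t)\in\R\times\R^n\times\R$, $\xi\in\R^n$ and $D\ge1$ put $t(z)=t$ and
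\begin{gather*}
P(z,\xi)=v+x\cdot\xi+\tfrac12t|\xi|^2,\qquad V(z,\xi)=x+t\xi,\\
L_{D,\xi}z=(P,V/D,t/D^2),\qquad |z|_{D,\xi}=\max\{|P|,|V|/D,|t|/D^2\}.
\end{gather*}
We use constantly that
\begin{equation}\label{taylor}
P(z,\xi+h)=P(z,\xi)+V(z,\xi)\cdot h+\tfrac12t|h|^2,\qquad V(z,\xi+h)=V(z,\xi)+th.
\end{equation}
In particular $|z|_{D',\xi'}\lc(1+D|\xi-\xi'|)^2|z|_{D,\xi}$ for $D'\ge D$.

A function is of \emph{type} $(D,\xi)$ if it equals $g\circ L_{D,\xi}$, with $\widehat g$ supported in a fixed compact subset of $(0,\infty)\times\R^{n+1}$. This set may be enlarged finitely many times. Type $(D',\xi')$ implies type $(D,\xi)$ if $D\le D'$ and $|\xi-\xi'|\le1/D$. Choose a Schwartz function $\phi=\phi_0\otimes\phi_1$ on $\R\times\R^{n+1}$ such that $\widehat\phi$ has compact support in $(0,\infty)\times\R^{n+1}$, $\phi_1$ is real and even, and convolution with
\[
\phi_{D,\xi}=D^{-n-2}\,\phi\circ L_{D,\xi}
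\]
reproduces functions of type $(D,\xi)$.

We need \eqref{BD} only for $p=q$, where $\beta(q)=0$, and in the following form. If $\tau$ is a ball of radius $1/D$, $D\le D'$, and $g_\xi$ is of type $(D',\xi)$, then
\begin{equation}\label{dec}
D^{-n-2}\Bigl\|\avg_{\xi\in\tau}g_\xi\Bigr\|_q^q\le C_\eps(D'/D)^\eps\Bigl(\avg_{\xi\in\tau}\bigl(D'^{-n-2}\|g_\xi\|_q^q\bigr)^{2/q}\Bigr)^{q/2}.
\end{equation}
Indeed, the change of variables $L_{D,\xi_0}$, with $\xi_0$ the center of $\tau$, reduces matters to $D=1$. One then splits $\tau$ into cubes of side $1/D'$ and applies \eqref{BD} and the Cauchy--Schwarz inequality. We often combine \eqref{dec} with H\"older's inequality in the form
\begin{equation}\label{holder}
\bigl(\avg_\tau N^{2/q}\bigr)^{q/2}\bigl(\avg_\tau B\bigr)^{1-q/2}\le\avg_\tau NB^{1-q/2}\qquad(N\ge0,\ B>0).
\end{equation}

Let $Q=\delta^{-1/2}$. We consider functions $F(z,\xi)$ which vanish for $|\xi|>1/4$ and for which $F(\cdot,\xi)$ is of type $(Q,\xi)$, and we write $f=\int F(\cdot,\xi)\,d\xi$. For a finite set $E\subset\mathbb Z^{n+2}$ let $E^*=E+[0,1]^{n+2}$ and
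\[
\mu(z,\xi)=\sum_{y\in E}\bigl(1+|P(z-y,\xi)|\bigr)^{-3/2}\Bigl(1+\frac{|V(z-y,\xi)|}Q+\frac{|t(z-y)|}{Q^2}\Bigr)^{-n-2}.
\]
It matters that the exponent $3/2$ lies between $1$ and $2$. Note that
\begin{equation}\label{mu}
\int\mu(z,\xi)\,dz\lc Q^{n+2}\#E,\qquad \mu(z+w,\xi)\lc(1+|w|_{Q,\xi})^{n+4}\mu(z,\xi).
\end{equation}

\begin{proposition}\label{weighted}
For $\eps>0$, $K\ge2$ and every positive $B\in L^1(\R^n)$,
\[
\int_{E^*}|f|^q\le C_\eps K^\eps\|B\|_1^{q/2-1}\iint|F(z,\xi)|^qB(\xi)^{1-q/2}\Bigl(1+\frac{\mu(z,\xi)^{q+1}}K\Bigr)\frac{dz\,d\xi}{Q^{n+2}}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} for $p>q$, assuming Proposition \ref{weighted}]
After a finite splitting and a linear change of variables, $f_k$ is of type $(Q,\xi_k)$, where the $\xi_k$ are the centers of disjoint balls $I_k\subset\{|\xi|\le1/4\}$ of radius $\approx1/Q$. Put $F(\cdot,\xi)=f_k/|I_k|$ for $\xi\in I_k$, and $F=0$ otherwise. Then $f=\sum f_k$ and
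\[
X:=Q^{-(n+2)/p}\Bigl(\int\|F(\cdot,\xi)\|_p^2\,d\xi\Bigr)^{1/2}\approx\delta^{-\beta(p)}\Bigl(\sum_k\|f_k\|_p^2\Bigr)^{1/2}.
\]
Fix $E$. Let $\Omega_1=\{\mu<2\}$ and $\Omega_u=\{u\le\mu<2u\}$ for $u=2,4,\dots$. Put $F^u(\cdot,\xi)=\phi_{Q,\xi}*(\one_{\Omega_u}F)(\cdot,\xi)$ and $f^u=\int F^ud\xi$, so that $f=\sum f^u$. By H\"older's inequality and \eqref{mu},
\[
\int_{E^*}|f^1|\lc\iint_{\Omega_1}\mu|F|\,\frac{dz\,d\xi}{Q^{n+2}}\lc(\#E)^{1/p'}X.
\]
For $u\ge2$ apply the proposition to $F^u$, with $K=u^{q+1}$ and with $B(\xi)$ decreasing to $\|(\one_{\Omega_u}F)(\cdot,\xi)\|_q^2$. By \eqref{mu}, $\int|F^u|^q(1+\mu^{q+1}/K)\,dz\lc\int\one_{\Omega_u}|F|^qdz$, and the $z$-sections of $\Omega_u$ have measure $\lc Q^{n+2}\#E/u$. Hence, for every $\eps>0$,
\[
\|f^u\|_{L^q(E^*)}\lc u^\eps(\#E/u)^{1/q-1/p}X.
\]
Summing in $u$ gives $\int_{E^*}|f|\lc(\#E)^{1/p'}X$.

Since $f$ has bounded spectrum, its supremum on a unit cube is dominated by a rapidly convergent sum of its integrals over translates of the cube. Therefore $\|f\|_{L^{p,\infty}}\lc X$. Thus the operator $(g_k)\mapsto\sum\phi_{Q,\xi_k}*g_k$ maps $\ell^2(L^p)$ to $L^{p,\infty}$ with norm $O(\delta^{-\beta(p)})$, for all $p>q$. As $p\ge2$, Minkowski's inequality gives $\ell^2(L^p)\subset(\ell^2(L^{p_0}),\ell^2(L^{p_1}))_{\theta,p}$ when $1/p=(1-\theta)/p_0+\theta/p_1$. Real interpolation now yields the strong type bound.
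\end{proof}

In \S\S\ref{three}--\ref{five} we prove Proposition \ref{weighted}. We may take $\eps$ small and $K$ large depending on $\eps$. Put
\[
H=K^\eps,\qquad \La=K^{20000}.
\]
We write $X\leps Y$ if $X\le C_\eps H^CY$, with $C$ depending only on $d$. It suffices to prove the proposition with such a loss. Factors $O(H^{-N})$, with $N$ arbitrary, are smaller than any fixed negative power of $K$. If $Q\le\La^4$ the proposition follows from \eqref{dec} and \eqref{holder}, so we assume $Q>\La^4$.

\section{Stopping scales}\label{three}

We make three independent random choices. The points $b\in E$ receive independent ranks $\rk b\in\{0,1,\dots\}$, with $\Pr(\rk b\ge r)=\La^{-r/20}$. A number $A$ is chosen uniformly in $[\La^3,2\La^3]$. Finally we choose $\upsilon$ uniformly in $[0,1]$ and call $\{K^{j+\upsilon}:j\in\mathbb Z\}$ the \emph{grid}. Random hierarchies and random radii are familiar from the theory of finite metric spaces \cite{TZ,CKR}.

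Let
\[
\rho(w,\xi)=\max\{\La^3,\ |V(w,\xi)|,\ \La|t(w)|^{1/2}\}.
\]
For $y\in E$ and $0\le k\le100$ let $D_k(y,\xi)$ be the minimum of $Q$ and of the numbers
\begin{equation}\label{Dk}
\rho(y-b,\xi),\qquad b\in E,\quad \rk b\ge k,\quad |P(y-b,\xi)|\le8^{\rk b}A.
\end{equation}
Thus $\La^3=D_0\le D_1\le\dots\le Q$. Let $\widehat D_k$ be the largest grid point not exceeding $D_k$, and put
\[
\sigma_k=\La^{-3/2}\widehat D_k,\qquad \ell_k=\La^{-1/2}\widehat D_k.
\]
These are again grid points. We shall use decoupling from $\sigma_k$ to $\ell_k$, and orthogonality from $\ell_k$ to $\sigma_{k+1}$.

For $r\ge0$ consider the points $b\in E$ in the slab $|P(y-b,\xi)|\le4\cdot8^r\La^3$. Let $\cN_r(y,\xi)$ consist of those of rank $r$ for which $\rho(y-b,\xi)$ is strictly smaller than for every point of higher rank in this slab. Order the slab by $\rho$. A point of rank at least $r$ has rank above $r$ with probability $\La^{-1/20}$, so
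\begin{equation}\label{EN}
\mathbb E\,\#\cN_r(y,\xi)\le\La^{1/20}.
\end{equation}

Let $\mathcal B_0(y)$ be the set of $\xi$ with $|\xi|\le3$ for which one of the following holds.
\begin{itemize}
\item[(a)] For some $r\ge0$ and $b\in\cN_r(y,\xi)$ we have $\bigl||P(y-b,\xi)|-8^rA\bigr|\le\La^2$.
\item[(b)] Some $D_k(y,\xi)$ is within a factor $1+\La^{-1/3}$ of a grid point.
\item[(c)] For some $k<100$ and some $b$ of rank $k$, the vector $w=y-b$ satisfies
\begin{gather*}
|P(w,\xi)|\le3\cdot8^k\La^3,\qquad |V(w,\xi)|\le\La|t(w)|^{1/2},\\
\La^2\le|t(w)|^{1/2}\le\La^{-7/5}D_{k+1}(y,\xi).
\end{gather*}
\item[(d)] $D_{100}(y,\xi)<Q$ and $\mu(y,\xi)\le K$.
\end{itemize}
Condition (c) describes the nearly null separated pairs.

\begin{lemma}\label{rare}
For every $y\in E$ we have $\mathbb E|\mathcal B_0(y)|\lc\La^{-1/20}$.
\end{lemma}

\begin{proof}
Fix $\xi$. Since $\cN_r$ does not depend on $A$, (a) has probability $\lc\sum_r\La^{1/20}8^{-r}\La^{-1}$ by \eqref{EN}. Condition (b) has probability $O(\La^{-1/3})$. If $\mu(y,\xi)\le K$, there are $O(K(8^r\La^3)^{3/2})$ points $b$ with $\rho(y-b,\xi)<Q$ and $|P(y-b,\xi)|\le2\cdot8^r\La^3$. So (d) has probability
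\[
\lc\sum_{r\ge100}\La^{-r/20}K(8^r\La^3)^{3/2}\lc K\La^{-1/2}.
\]

Now fix the random choices, $k<100$, and $b$ of rank $k$. Write $w=y-b$ and $T=|t(w)|^{1/2}$. The $\xi$ for which (c) holds with this $b$ lie in a ball of radius $\La/T$. We claim that if $\xi$ is one of them, then
\[
b\in\cN_k(y,\xi')\quad\text{whenever}\quad|\xi'-\xi|\le\La^{11/10}/T.
\]
By \eqref{taylor}, $|P(w,\xi')|\le4\cdot8^k\La^3$ and $\rho(w,\xi')\le2\La^{11/10}T$. If the claim fails, some $b'$ of higher rank satisfies the same two bounds. Then $w'=y-b'$ has $|t(w')|\le4\La^{1/5}T^2$. Using \eqref{taylor} to return to $\xi$, we find
\[
|P(w',\xi)|\le4\cdot8^k\La^3+C\La^{12/5}\le8^{k+1}A,\qquad\rho(w',\xi)\lc\La^{13/10}T.
\]
Hence $D_{k+1}(y,\xi)\lc\La^{13/10}T$, which contradicts $D_{k+1}(y,\xi)\ge\La^{7/5}T$.

Comparing the volumes of the two balls and summing in $b$, we see that (c) holds on a set of measure $\lc\La^{-n/10}\sum_{k<100}\int_{|\xi'|\le4}\#\cN_k(y,\xi')\,d\xi'$. Now use \eqref{EN}.
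\end{proof}

Define
\[
\mathcal B_{j+1}(y)=\mathcal B_j(y)\cup\{|\xi|\le3:\cM\one_{\mathcal B_j(y)}(\xi)>K^{-4}\},\qquad G_j(y)=\{|\xi|\le3\}\setminus\mathcal B_j(y).
\]
The maximal theorem gives $\mathbb E|\mathcal B_{201}(y)|\lc K^{804}\La^{-1/20}=K^{-196}$. So each $y$ belongs to
\[
E_0=\{y\in E:|\mathcal B_{201}(y)|\le K^{-4}\}
\]
with probability at least $1/2$. We fix the random choices so that
\begin{equation}\label{half}
\int_{E^*}|f|^q\le2\int_{E_0^*}|f|^q.
\end{equation}

\begin{lemma}\label{stable}
Let $\xi\in G_0(y)$, $k\le100$ and $\sigma=\sigma_k(y,\xi)$.

(i) $D_k(y,\xi)$ does not change if $8^{\rk b}A$ in \eqref{Dk} is replaced throughout by $8^{\rk b}A+\La^2$, or throughout by $8^{\rk b}A-\La^2$.

(ii) If $y'\in E$, $|y'-y|_{\sigma,\xi}\le K^2$ and $|\xi'-\xi|\le K^2/\sigma$, then $\widehat D_k(y',\xi')=\widehat D_k(y,\xi)$.
\end{lemma}

\begin{proof}
(i) Among the minimizers for the enlarged widths choose $b$ of maximal rank $r$. Then $b\in\cN_r(y,\xi)$, since a point of higher rank in the slab defining $\cN_r$ is admissible in \eqref{Dk}. As (a) fails, $b$ is admissible also for the reduced widths.

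(ii) Let $D=D_k(y,\xi)$, so that $|\xi'-\xi|\le K^3\La^{3/2}/D$. Suppose that one of $\rho(y-b,\xi)$ and $\rho(y'-b,\xi')$ is at most $D$. By \eqref{taylor} they differ by $O(K^6\La^{-1/2}D)$, and $|P(y-b,\xi)-P(y'-b,\xi')|\lc K^3\La^{3/2}$. Hence (i) gives $D_k(y',\xi')=D(1+O(K^6\La^{-1/2}))$. The assertion follows because (b) fails.
\end{proof}

Let $\lambda$ be one of the functions $\sigma_k,\ell_k$, and fix $y$ and $\xi$. By (ii), all $\xi_0\in G_0(y)$ with $|\xi-\xi_0|\le2/\lambda(y,\xi_0)$ have the same value of $\lambda(y,\xi_0)$. Therefore
\begin{equation}\label{overlap}
\int_{G_0(y)}\lambda(y,\xi_0)^n\,\one\bigl[|\xi-\xi_0|\le2/\lambda(y,\xi_0)\bigr]\,d\xi_0\lc1.
\end{equation}

\section{The induction on stopping scales}\label{four}

Let $\chi\ge0$ be smooth, supported in the unit ball of $\R^n$, of integral $1$, and equal to a positive constant on $\{|\xi|\le1/2\}$. Put $\chi_D=D^n\chi(D\,\cdot)$ and, for $1\le D\le Q$,
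\[
F_D(z,\xi_0)=\int\chi_D(\xi-\xi_0)F(z,\xi)\,d\xi,\qquad B_D(\xi_0)=\avg_{|\xi-\xi_0|\le2/D}B(\xi).
\]
Then $F_D(\cdot,\xi_0)$ is of type $(D,\xi_0)$.

We work on triples $i=(D,\xi_0,z)$, with the measure $\nu$ given by $D^{-n-2}d\xi_0\,dz$ and counting measure in $D$. For a function $h$ on a set $Z$ of triples let
\[
[h]_Z=\int_Z|h(i)|^qB_D(\xi_0)^{1-q/2}\,d\nu(i).
\]
We write $[F]_Z$ when $h(i)=F_D(z,\xi_0)$.

Let $C_0$ be a large constant. For $1\le j\le201$ and $\lambda$ one of the $\sigma_k,\ell_k$, let $Z_j(\lambda)$ be the set of triples for which some $y\in E$ satisfies
\[
\xi_0\in G_j(y),\qquad\lambda(y,\xi_0)=D,\qquad|z-y|_{D,\xi_0}\le C_0^{202-j}H.
\]
Choose such a $y=y(i)$ measurably and call it the \emph{anchor} of $i$. Put $\Phi_j(\lambda)=[F]_{Z_j(\lambda)}$. The induction starts from
\[
Z_{\rm in}=\{(1,\xi_0,z):|\xi_0|\le1/4,\ z\in E_0^*\},
\]
where the anchor is the corner $y\in E_0$ of the cube containing $z$.

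Given $i$, we write $y$ for its anchor, $\tau$ and $2\tau$ for the balls about $\xi_0$ of radii $1/D$ and $2/D$, and $\chi_i=\chi_D(\cdot-\xi_0)$. In estimating $[F]_Z$ we may ignore triples with $|\xi_0|>1$, on which $F_D$ vanishes. For the remaining $i\in Z_{j+1}(\lambda)$, and also for $i\in Z_{\rm in}$ with $j=201$, we have
\begin{gather}
|2\tau\setminus G_j(y)|\lc K^{-4}|\tau|,\label{few}\\
|z-w-y|_{D',\xi}\le C_0^{202-j}H\qquad(\xi\in\tau,\ D'\ge D,\ |w|_{D',\xi}\le H).\label{inside}
\end{gather}

The errors will be measured by
\begin{gather*}
F^\sharp(y,\xi)=\mu(y,\xi)\sup_w\frac{|F(y+w,\xi)|}{(1+|w|_{Q,\xi})^{2n+8}},\\
\cE=\sum_{y\in E}\int F^\sharp(y,\xi)^qB(\xi)^{1-q/2}\,d\xi.
\end{gather*}
Since $F(\cdot,\xi)$ is of type $(Q,\xi)$, the $q$-th power of the supremum is
\[
\lc Q^{-n-2}\int|F(y+w,\xi)|^q(1+|w|_{Q,\xi})^{-(2n+8)q}\,dw.
\]
Hence, by \eqref{mu},
\begin{equation}\label{E}
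\cE\lc\iint|F|^qB^{1-q/2}\mu^{q+1}\,\frac{dz\,d\xi}{Q^{n+2}}.
\end{equation}
Put $F^\sharp_i=F^\sharp(y,\cdot)\one_{2\tau}$. As $\mu(y,\xi)\ge1$, for $\xi\in\tau$ and $D\le D'\le Q$ we have
\begin{equation}\label{max}
|F_{D'}(z-w,\xi)|\leps(1+|w|_{D',\xi})^{2n+8}\cM F_i^\sharp(\xi).
\end{equation}

Call a function $R$ on $Z$ \emph{negligible} if
\[
|R(i)|\leps K^{-1/2}\bigl(\avg_{2\tau}(F^\sharp_i)^2\bigr)^{1/2}.
\]
By \eqref{holder} and \eqref{overlap} this implies $[R]_Z\leps K^{-1}\cE$. By \eqref{few} and the $L^2$ maximal theorem, the function
\begin{equation}\label{neg}
\avg_{2\tau}\ \bigl(K^{-1/2}+\cM\one_{2\tau\setminus G_j(y)}\bigr)\,\cM F_i^\sharp
\end{equation}
is negligible.

\begin{lemma}\label{short}
Let $Z\subset Z_{j+1}(\lambda)$, or let $Z=Z_{\rm in}$ and $j=201$. Suppose that for each $i\in Z$ the function $\ell_k(y,\cdot)$ is constant on $\tau$, with value $D'\in[D,\La^3D]$. Then
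\[
[F]_Z\leps\Phi_j(\ell_k)+K^{-1}\cE.
\]
\end{lemma}

\begin{proof}
The ratio $D'/D$ takes $O(1)$ values, so we may fix it. If it is $1$, then $Z\subset Z_j(\ell_k)$. Otherwise it is at least $K$. Let $h(D',\xi,z)=F_{D'}(z,\xi)$ on $Z_j(\ell_k)$, and $h=0$ elsewhere. We claim that, up to a negligible function,
\begin{equation}\label{rep}
F_D(z,\xi_0)=\int\chi_i(\xi)\bigl(\phi_{D',\xi}*h(D',\xi,\cdot)\bigr)(z)\,d\xi.
\end{equation}
Replacing $F$ by $F_{D'}=\phi_{D',\xi}*F_{D'}$ in the definition of $F_D$ gives an error $\lc K^{-1}\avg_{2\tau}|F(z,\cdot)|$. If $\xi\in\tau\cap G_j(y)$, then by \eqref{inside} we have $h=F_{D'}$ at all points $z-w$ with $|w|_{D',\xi}\le H$. By \eqref{max}, replacing $F_{D'}$ by $h$ in the convolution then costs $O(H^{-N}\cM F_i^\sharp(\xi))$. For the other $\xi\in\tau$ it costs $\leps\cM F_i^\sharp(\xi)$. Thus all errors are controlled by \eqref{neg}.

For fixed $D$ and $\xi_0$ apply \eqref{dec} to the right side of \eqref{rep}. The loss is $\leps1$, because $D'/D\le\La^3$. Then use \eqref{holder} and the bound $\avg_\tau B_{D'}\lc B_D(\xi_0)$. Integrating in $\xi_0$ and summing in $D$ gives $[h]_{Z_j(\ell_k)}=\Phi_j(\ell_k)$.
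\end{proof}

The next estimate has no restriction on the ratio of the scales. It is proved in \S\ref{five}.

\begin{proposition}\label{long}
Let $k<100$, and let $Z$ be the set of $i\in Z_{j+1}(\ell_k)$ with $\sigma_{k+1}(y,\xi_0)>KD$. Then
\[
[F]_Z\leps\Phi_j(\sigma_{k+1})+K^{-1}\cE.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{weighted}]
On $Z_{\rm in}$ we have $F_1=\chi(0)f$ and $B_1\lc\|B\|_1$. Since $\ell_0$ is constant, \eqref{half} and Lemma \ref{short} give
\[
\|B\|_1^{1-q/2}\int_{E^*}|f|^q\leps\Phi_{201}(\ell_0)+K^{-1}\cE.
\]
Next we claim that
\begin{equation}\label{step}
\Phi_{j+2}(\ell_k)\leps\Phi_j(\ell_{k+1})+K^{-1}\cE\qquad(k<100).
\end{equation}
Consider first the triples of $Z_{j+2}(\ell_k)$ with $\sigma_{k+1}(y,\xi_0)\le KD$. By Lemma \ref{stable}(ii), $\ell_{k+1}(y,\cdot)$ is constant on $\tau$, with value in $[D,K\La D]$, so Lemma \ref{short} applies. The other triples contribute $\leps\Phi_{j+1}(\sigma_{k+1})+K^{-1}\cE$, by Proposition \ref{long}. Lemma \ref{short} applies to $Z_{j+1}(\sigma_{k+1})$ as well, again by Lemma \ref{stable}(ii). This proves \eqref{step}.

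After $100$ applications of \eqref{step} we reach $\Phi_1(\ell_{100})$. Let $\widehat Q$ be the largest grid point not exceeding $Q$. The triples with $D=\La^{-1/2}\widehat Q$ contribute
\[
\leps\iint|F|^qB^{1-q/2}\,\frac{dz\,d\xi}{Q^{n+2}},
\]
by \eqref{dec} with $D'=Q$ and \eqref{holder}. For the other triples, Lemma \ref{stable}(ii) gives $D_{100}(y,\cdot)<Q$ on $2\tau$. Since (d) fails on $G_0(y)$, we have $\mu(y,\cdot)>K$ on $2\tau\cap G_0(y)$. So $F_D$ is negligible on these triples, by \eqref{few}. An application of \eqref{E} finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{long}}\label{five}

We use a $TT^*$ argument. Directions in which too many points of $E$ accumulate have to be removed without destroying the cancellation in the kernel. For this purpose we first construct a positive semidefinite kernel. The identity \eqref{ims} below is a variant of the IMS localization formula, see \cite{Si}.

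\subsection{An auxiliary kernel}
For $s>0$ define the following functions of $(w,\xi)$:
\[
Y_s=\Bigl(\frac1s,\frac Vs,\frac{Kt}{s^2}\Bigr),\qquad \omega_s=\Bigl(1+\frac{P^2}{K^2}+|Y_s|^2\Bigr)^{-1/2}(1+|Y_s|^2)^{-n-1}.
\]
Let $a_s(z,\xi)\in\ell^2(E;\R^{n+2})$ be the vector with entries $K^{-1}(\omega_sY_s)(z-y,\xi)$, $y\in E$, and put
\[
m_s(z,\xi)=\int_0^s|a_u(z,\xi)|^2\,\frac{du}u.
\]
The logarithmic derivative of $|Y_s|^2$ with respect to $\log s$ lies in $[-4,-2]$. Hence
\begin{equation}\label{ms}
m_s(z,\xi)\approx K^{-2}\sum_{y\in E}\bigl(\omega_s^2\,(1+|Y_s|^2)\bigr)(z-y,\xi).
\end{equation}
Say that $w$ is \emph{$s$-small} at $\xi$ if $|P(w,\xi)|\lc K$, $|V(w,\xi)|\lc s$ and $|t(w)|\lc s^2/K$. From \eqref{ms} and \eqref{taylor} we read off the following.
\begin{itemize}
\item[(m1)] $m_s\lc K^{-1/2}\mu$ for $s\le Q$.
\item[(m2)] For $s\ge1$, the vector $z-y$ is $s$-small at $\xi$ for $O(K^2m_s(z,\xi))$ points $y\in E$.
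\item[(m3)] $m_s(z,\xi)\approx m_s(z',\xi')$ if $z-z'$ is $s$-small at $\xi$ and $|\xi-\xi'|\lc K/s$. Also $m_s\le m_{s'}\lc(s'/s)^Cm_s$ for $s\le s'$.
\item[(m4)] $|a_s|^2\lc m_s$, $\ |\partial_\xi^\gamma a_s|\lc(s/K)^{|\gamma|}|a_s|$, and $|\partial_\xi^\gamma m_s|\lc(s/K)^{|\gamma|}m_s$.
\end{itemize}
For (m4), note that $|\partial_\xi^\gamma(P/K,Y_s)|\lc(s/K)^{|\gamma|}|Y_s|$ when $\gamma\ne0$.

Let primes denote evaluation at $z'$ instead of $z$, and let $w=z-z'$. Define
\[
\cK_S(z,z';\xi)=e^{-(m_S+m_S')/2}+\int_0^Se^{-(m_s+m_s')/2}\langle a_s,a_s'\rangle\,g_s\,\frac{ds}s,
\]
where
\[
g_s=\exp\bigl(-|V(w,\xi)|^2/s^2-K^2t(w)^2/s^4\bigr).
\]
Both terms of $\cK_S$ are positive semidefinite kernels in $(z,z')$. Moreover $\cK_S(z,z;\xi)=1$, so $|\cK_S|\le1$.

\begin{lemma}\label{kernel}
Let $r\ge1$ and $|t(w)|\le r^2/H^2$. Suppose that $|P(w,\xi)|\lc H$ and $|V(w,\xi)|\approx r$ on a ball $I$ of radius $H/r$. Put
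\[
\varrho_0=\max\{r,(K|t(w)|)^{1/2}\},\qquad S_0=Kr/H,\qquad W=(1+m_{\varrho_0}(z,\xi))^{-2}.
\]
Then $W$ is essentially constant on $I$, and for $\xi\in I$
\begin{align}
|\partial_\xi^\gamma\cK_S|&\lc(r/H)^{|\gamma|}W&&(\varrho_0\le S\le S_0),\label{k1}\\
|\cK_S-\cK_{S_0}|&\lc(H/K)^2W&&(S\ge S_0).\label{k2}
\end{align}
\end{lemma}

\begin{proof}
Since $\varrho_0\le K^{1/2}r\le S_0$, the first assertion follows from (m3). For $s\le S_0$ we have $s/K\le r/H$, and $|\partial^\gamma_\xi g_s|\lc(r/H)^{|\gamma|}(1+\varrho_0/s)^{-N}$. By (m4), the derivative of order $\gamma$ of the integrand in $\cK_S$ is
\[
\lc(r/H)^{|\gamma|}\cdot|a_s||a_s'|e^{-(m_s+m_s')/4}\cdot e^{-m_s/8}(1+\varrho_0/s)^{-N}.
\]
The last factor is $\lc W$ by (m3). The middle factor has bounded integral with respect to $ds/s$, by the Cauchy--Schwarz inequality and the definition of $m_s$. The first term of $\cK_S$ is estimated directly by (m4). This proves \eqref{k1}.

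For \eqref{k2} we use the identity
\begin{equation}\label{ims}
s\,\partial_s\cK_s=-e^{-(m_s+m_s')/2}\Bigl(\tfrac12|a_s-a_s'|^2+\langle a_s,a_s'\rangle(1-g_s)\Bigr).
\end{equation}
Let $s\ge S_0$. When $z$ is replaced by $z'$, the quantity $P/K$ changes by $O(H/K)$ and $Y_s$ changes by $O(HS_0/(Ks))$. Hence, by \eqref{ms},
\[
|a_s-a_s'|^2+|\langle a_s,a_s'\rangle|(1-g_s)\lc(H/K)^2\bigl(|a_s|^2+(S_0/s)^2m_s\bigr).
\]
Integrating \eqref{ims} over $s\ge S_0$ gives the bound $(H/K)^2e^{-m_{S_0}/4}\lc(H/K)^2W$.
\end{proof}

\subsection{Reduction to an $L^2$ estimate}
Let $Z$ be as in Proposition \ref{long} and write $\sigma=\sigma_{k+1}$. For $i\in Z$ we have
\begin{equation}\label{levels}
\ell_k(y,\xi)=D\ \text{ on }2\tau,\qquad\sigma(y,\xi)>KD\ \text{ on }2\tau\cap G_j(y).
\end{equation}
The first statement is Lemma \ref{stable}(ii) at $\xi_0$. If the second failed at some $\xi$, the same lemma at $\xi$ would give $\sigma(y,\xi_0)\le KD$.

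If $m_{KD}(z,\xi_0)>1$, then (m1), (m3) and \eqref{mu} give $K^{1/2}\leps\mu(y,\cdot)$ on $2\tau$, so $F_D$ is negligible on such triples. We remove them, and assume that
\begin{equation}\label{light}
m_{KD}(z,\xi_0)\le1\qquad(i\in Z).
\end{equation}

Multiply $\phi_0$ and $\phi_1$ by even bump functions at scale $H$, equal to $1$ near the origin. This gives $\phi^H=\phi_0^H\otimes\phi_1^H$ such that $\phi^H_{D,\xi}$ is supported in $\{|w|_{D,\xi}\le H\}$. For $i\in Z$ define, with $\sigma=\sigma(y,\xi)$,
\[
Th(i)=\int_{G_j(y)}\chi_i(\xi)\,e^{-m_{K\sigma}(z,\xi)/2}\bigl(\phi^H_{\sigma,\xi}*h(\sigma,\xi,\cdot)\bigr)(z)\,d\xi.
\]

Let $h(D,\xi,z)=F_D(z,\xi)$ on $Z_j(\sigma_{k+1})$, and $h=0$ elsewhere. We claim that $F_D(z,\xi_0)-Th(i)$ is negligible. First,
\[
\int_{G_j(y)}\chi_i(\xi)F_{\sigma(y,\xi)}(z,\xi)\,d\xi=\int\Xi(\xi')F(z,\xi')\,d\xi',
\]
where
\[
\Xi(\xi')=\int_{G_j(y)}\chi_i(\xi)\chi_{\sigma(y,\xi)}(\xi-\xi')\,d\xi.
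\]
By \eqref{levels} and \eqref{overlap}, $\Xi$ is supported in $2\tau$ and is $O(D^n)$. If $\xi'\in2\tau\cap G_j(y)$, Lemma \ref{stable}(ii) allows us to replace $\sigma(y,\xi)$ by $\sigma(y,\xi')$ in the integral for $\Xi$. It follows that almost everywhere on $2\tau$
\[
|\Xi-\chi_i|\lc D^n\bigl(K^{-1}+\cM\one_{2\tau\setminus G_j(y)}\bigr).
\]
Secondly, by \eqref{inside} and \eqref{max}, for $\xi\in\tau\cap G_j(y)$ we have
\[
\bigl(\phi^H_{\sigma,\xi}*h(\sigma,\xi,\cdot)\bigr)(z)=\bigl(\phi^H_{\sigma,\xi}*F_\sigma(\cdot,\xi)\bigr)(z)=F_\sigma(z,\xi)+O(H^{-N}\cM F_i^\sharp(\xi)).
\]
Thirdly, (m3), (m1) and \eqref{mu} give $m_{K\sigma}(z,\xi)\leps K^{-1/2}\mu(y,\xi')$ whenever $|\xi'-\xi|\le1/\sigma$. Since $F^\sharp$ contains the factor $\mu$, inserting $e^{-m_{K\sigma}/2}$ costs $\leps K^{-1/2}\cM F_i^\sharp(\xi)$. All three errors are controlled by \eqref{neg}, and the claim follows.

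It remains to prove that $[Th]_Z\leps[h]$ for general $h$, where the right side is taken over all triples. If $|h(D,\xi,\cdot)|\le B_D(\xi)^{1/2}$, then Kolmogorov's inequality gives
\[
|Th(i)|\lc\avg_\tau\bigl(\cM(B\one_{2\tau})\bigr)^{1/2}\lc B_D(\xi_0)^{1/2}.
\]
By interpolation with change of weights it therefore suffices to show that
\begin{equation}\label{L2}
\|T\|_{L^2(\nu)\to L^2(Z,\nu)}\leps1.
\end{equation}

\subsection{Proof of \eqref{L2}}
Let $i=(D,\xi_0,z)$ and $i'=(D',\xi_0',z')$ belong to $Z$, with anchors $y,y'$ and balls $\tau,\tau'$. Write $w=z-z'=(v,x,t)$. Unless another argument is shown, $P$ and $V$ are evaluated at $(w,\xi)$. Let $\kappa_0,\kappa_1$ be the autocorrelations of $\phi_0^H,\phi_1^H$. They have uniformly bounded derivatives, $\kappa_0\otimes\kappa_1$ is supported where each of its three arguments has size at most $2H$, and $\kappa_1$ is even. Put
\begin{gather*}
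\mathcal T(i,i')=\int\chi_i(\xi)\chi_{i'}(\xi)\,\kappa_0(P)\,\Theta(\xi)\,d\xi,\\
\Theta(\xi)=\one\bigl[\xi\in G_j(y)\cap G_j(y'),\ \sigma(y',\xi)=\sigma\bigr]\ \kappa_1\Bigl(\frac V\sigma,\frac t{\sigma^2}\Bigr)\,\cK_{K\sigma}(z,z';\xi),
\end{gather*}
where $\sigma=\sigma(y,\xi)$. The kernel of $TT^*$ is obtained by keeping only the first term of $\cK_{K\sigma}$. Products of positive semidefinite kernels are positive semidefinite, so $TT^*\le\mathcal T$ as quadratic forms. We show that $\mathcal T$ has norm $\leps1$.

Let $\bar D=\max\{D,D'\}$ and $\Delta=|x|^2-2vt$, so that
\begin{equation}\label{lor}
|V|^2=\Delta+2tP.
\end{equation}
We call the pair $(i,i')$
\begin{itemize}
\item \emph{near} if $|t|\le H^4\bar D^2$ and $\Delta\le H^8\bar D^2$;
\item \emph{tangent} if it is not near and $\Delta<H^2|t|$; then $|t|>H^4\bar D^2$;
\item \emph{transversal} if it is not near and $\Delta\ge H^2|t|$; then $r:=\sqrt\Delta\ge H^3\bar D$.
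\end{itemize}

\medskip\noindent\emph{Tangent and near pairs.}
Suppose that the integrand of $\mathcal T(i,i')$ is nonzero at $\xi$. Then $|P|\le2H$ and $|t|\le2H\sigma^2$, and $\sigma>K\bar D$ by \eqref{levels}. In particular
\[
D_k(y',\xi)<K\La^{1/2}D'<D_{k+1}(y',\xi).
\]
So $D_k(y',\xi)=\rho(y'-b,\xi)$ for some $b$ of rank exactly $k$ with $|P(y'-b,\xi)|\le8^kA$. Note that $|t(y'-b)|\le K^2D'^2/\La$. The vector $u=y-b$ equals $w+(y-z)+(z'-y')+(y'-b)$, and therefore
\begin{equation}\label{u}
\begin{gathered}
|P(u,\xi)|\le8^kA+CH,\qquad|t(u)-t|\lc H\bar D^2,\\
|V(u,\xi)|\le|V|+CH\bar D+D_k(y',\xi).
\end{gathered}
\end{equation}
Moreover $|t(u)|^{1/2}\le CH^{1/2}\sigma\le\La^{-7/5}D_{k+1}(y,\xi)$. Since (c) fails for $(y,\xi)$, we conclude that
\begin{equation}\label{notc}
\La|t(u)|^{1/2}<\max\{\La^3,|V(u,\xi)|\}.
\end{equation}

If the pair is tangent, then \eqref{lor} and \eqref{u} give $|t(u)|\approx|t|$ and $|V(u,\xi)|\lc K\La^{1/2}|t|^{1/2}$. Also $|t|^{1/2}\ge\bar D\ge\La^{5/2}/K$. This contradicts \eqref{notc}. Thus \emph{tangent pairs do not contribute}.

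Suppose that the pair is near and $D'<D$. Then $|V|\lc H^4D$, and $D_k(y',\xi)<\widehat D_k(y,\xi)=\La^{1/2}D$. Lemma \ref{stable}(i), \eqref{u} and \eqref{notc} give
\[
D_k(y,\xi)\le\rho(u,\xi)\le\widehat D_k(y,\xi)\bigl(1+CH^4\La^{-1/2}\bigr),
\]
which is impossible since (b) fails. By symmetry, near pairs contribute only if $D=D'$. In that case $|w|_{D,\xi}\lc H^4$, and since $|\kappa_0\Theta|\lc1$, Schur's test bounds this part of $\mathcal T$ by $O(H^C)$.

\medskip\noindent\emph{Transversal pairs.}
Use a smooth partition of unity in $\xi$, subordinate to boundedly overlapping balls $I$ of radius $H/r$. Only balls that meet $\tau\cap\tau'\cap\{|P|\le2H\}$ matter. They lie in $2\tau\cap2\tau'$, and by \eqref{lor} and \eqref{taylor} they satisfy the hypotheses of Lemma \ref{kernel}. On each of them we approximate $\Theta$ by a smooth function $\Theta_I$.

Suppose first that $\sigma_I:=\sigma(y,\xi_1)\le Kr$ for some $\xi_1\in I\cap G_j(y)$. By Lemma \ref{stable}(ii), $\sigma(y,\cdot)=\sigma_I$ on $I$. We put
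\[
\Theta_I=\kappa_1(V/\sigma_I,t/\sigma_I^2)\,\cK_{\min\{K\sigma_I,S_0\}}.
\]
This vanishes on $I$ unless $r\lc H\sigma_I$, in which case $K\sigma_I\ge\varrho_0$.

If there is no such $\xi_1$, put $\Theta_I=\kappa_1(0)\cK_{S_0}$. In this case $\sigma(y,\xi)>Kr$ on $I\cap G_j(y)$. As $\kappa_1$ is even, $\kappa_1(V/\sigma,t/\sigma^2)=\kappa_1(0)+O(K^{-2})$ on that set.

In both cases, if $\xi\in I\cap G_j(y)$ and $r\lc H\sigma(y,\xi)$, then $|y-y'|_{\sigma,\xi}\lc H$. So the condition $\sigma(y',\xi)=\sigma$ in $\Theta$ holds automatically, by Lemma \ref{stable}(ii). Lemma \ref{kernel} now gives, on $I$,
\[
|\partial^\gamma\Theta_I|\lc(r/H)^{|\gamma|}W,\qquad|\Theta-\Theta_I|\leps\bigl(K^{-2}+\one_{G_j(y)^c}+\one_{G_j(y')^c}\bigr)W.
\]

Up to $O(H^{-N})$, $\kappa_0$ is the autocorrelation of $\phi_0$, whose Fourier transform has compact support in $(0,\infty)$. After rescaling $I$ to the unit ball, the quadratic polynomial $P$ has gradient of size $\approx H$ and bounded second derivatives. Integration by parts therefore shows that $\Theta_I$ contributes $O(H^{-N}D^nD'^nW|I|)$ to $\mathcal T(i,i')$.

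Let $\varrho=\max\{\varrho_0,K\bar D\}$ and $W^*=(1+m_\varrho(z,\xi))^{-2}$. The vector $w$ is $\varrho$-small at $\xi\in I$. So by (m3), $W^*$ is symmetric in $i,i'$ up to constants. If $\varrho=K\bar D$, then $m_\varrho(z,\xi)\lc1$ by \eqref{light} and (m3). Thus $W\lc W^*$ in all cases, and
\begin{equation}\label{Tbound}
|\mathcal T(i,i')|\leps D^nD'^n\int_{2\tau\cap2\tau'\cap\{|P|\lc H\}}\bigl(K^{-2}+\one_{G_j(y)^c}+\one_{G_j(y')^c}\bigr)W^*\,d\xi.
\end{equation}

Fix $i$ and $\xi$. Consider the measure $D'^nd\nu(i')$ on the set of $i'$ that are transversal to $i$ and satisfy $\xi\in2\tau'$ and $|P|\lc H$. By \eqref{overlap}, the triples with a given anchor $y'$ have mass $\leps1$. If $\varrho\le s$, then $z-y'$ is $s$-small at $\xi$, because $\bar D\le s/K$. By (m2), the triples with $\varrho\le s$ therefore have mass $\leps K^2m_s(z,\xi)$. Since $m_s$ is continuous and increasing in $s$, those with $m_\varrho(z,\xi)\le2^l$ have mass $\leps K^22^l$. Summing over $l\ge0$, we see that the integral of $W^*$ with respect to this measure is $\leps K^2$.

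Consequently the term $K^{-2}$ in \eqref{Tbound} gives a kernel whose integrals in $i'$ and in $i$ are both $\leps1$. By \eqref{few}, the term $\one_{G_j(y)^c}$ gives a kernel whose integrals in $i'$ are $\leps K^{-2}$ and whose integrals in $i$ are $\leps K^2$. The third term is symmetric to this one. By Schur's test each of the three has norm $\leps1$. This proves \eqref{L2} and Proposition \ref{long}. \qed

\section{More on endpoints}\label{six}

\begin{proof}[Proof of Theorem \ref{main} for $2\le p\le q$]
We use the exponential sums of Bourgain \cite{Bo}, in the coordinates of \S\ref{two}. Let $C_1$ be large, let $N$ be an integer comparable to a small multiple of $Q$, and put
\[
f_k(z)=\psi(\delta z)\,e^{iP(z,\,C_1k/Q)},\qquad k\in\{1,\dots,N\}^n.
\]
Here $\widehat\psi$ is supported near the origin and $|\psi|\ge1$ on the unit ball. Up to a fixed linear change of variables, these functions have spectra in plates with $\sqrt\delta$-separated directions. By periodicity,
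\[
\Bigl\|\sum f_k\Bigr\|_p\gtrsim\|S\|_{L^p(\mathbb T^{n+1})}\|\psi(\delta\,\cdot)\|_p,\qquad S(x,t)=\sum_ke^{2\pi i(k\cdot x+|k|^2t)}.
\]
So \eqref{W} with $\eps=0$ would give $\|S\|_p\lc N^{n-(n+2)/p}$. For $p<q$ this contradicts $\|S\|_2=N^{n/2}$.

For $p=q$ let $l\le N^{1/2}$ be odd, let $(a,l)=1$, and let $\mathbf a\in(\mathbb Z/l)^n$. The evaluation of Gauss sums gives $|S|\approx(N/\sqrt l)^n$ on the box $|x-\mathbf a/l|\le c/N$, $|t-a/l|\le c/N^2$, if $c$ is small. These boxes are disjoint and $nq=2(n+2)$. Hence, with Euler's function $\varphi$,
\[
\|S\|_q^q\gtrsim N^{n+2}\sum_{l\le N^{1/2},\ l\text{ odd}}\frac{\varphi(l)}{l^2}\gtrsim N^{nq/2}\log N.
\]
Since $n-(n+2)/q=n/2$, the assertion for \eqref{W} follows, and it implies the one for \eqref{BD}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ls}]
Let $\eta\in C_c^\infty(1/2,3)$ and $\psi\in C_c^\infty(1/2,2)$, and put
\[
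T_kf(x,t)=2^{-k(d-1)/2}\eta(t)\,e^{it\sqrt{-\Delta}}\psi(2^{-k}\sqrt{-\Delta})f(x).
\]
As in \cite{W}, split $f$ into pieces $f_\theta$ with frequencies in sectors of aperture $2^{-k/2}$. On each piece the propagator is bounded on $L^p$ for $|t|\lc1$, and $\sum\|f_\theta\|_p^p\lc\|f\|_p^p$. After rescaling, Theorem \ref{main} with $\delta=2^{-k}$ gives
\begin{equation}\label{Tk}
\|T_kf\|_p+2^{-k}\|\nabla_{x,t}T_kf\|_p\lc2^{-kd/p}\|f\|_p\qquad(q<p<\infty).
\end{equation}
By Littlewood--Paley theory it suffices to show that the finite sums $g=\sum_k2^{kd/p}T_kf_k$ satisfy $\|g\|_p\lc(\sum\|f_k\|_p^p)^{1/p}$. We use the sharp function argument of Pramanik, Rogers and Seeger \cite{PRS}.

For $j\ge0$ let $S_j$ be the supremum of
\[
2^{(l+j)d/p}\avg_J|T_{l+j}f_{l+j}|
\]
over $l\ge0$ and over the cubes $J$ of side $2^{-l}$ containing a given point. Fix $p_0\in(q,p)$. If $p$ is replaced by $p_0$, then \eqref{Tk} and the maximal theorem give $\|S_j\|_{p_0}\lc(\sum\|f_k\|_{p_0}^{p_0})^{1/p_0}$.

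If $p$ is replaced by $\infty$, then $\|S_j\|_\infty\lc2^{-jd/p_0}\sup_k\|f_k\|_\infty$. To see this, let $k=l+j$ and let $(x_J,t_J)$ be the center of $J$. The kernel of $T_k$ is $O(2^k(1+2^k||x-y|-t|)^{-N})$. So the part of $f_k$ outside the shell $||x_J-y|-t_J|\le C2^{-l}$ contributes $O(2^{-j(N-1)})\|f_k\|_\infty$. By \eqref{Tk}, the part inside contributes
\[
\lc|J|^{-1/p_0}2^{-kd/p_0}2^{-l/p_0}\|f_k\|_\infty=2^{-jd/p_0}\|f_k\|_\infty.
\]
Linearizing and interpolating, we get $\|S_j\|_p\lc2^{-j\gamma}(\sum\|f_k\|_p^p)^{1/p}$ for some $\gamma>0$.

On a cube of side $2^{-l}$, estimate the terms of $g$ with $k<l$ by the Poincar\'e inequality. This shows that the Fefferman--Stein sharp function of $g$ is
\[
\lc\sup_k2^{kd/p}\cM(2^{-k}\nabla T_kf_k)+\cM\Bigl(\sum_jS_j\Bigr).
\]
The corollary follows from \eqref{Tk} and the bound for $S_j$.
\end{proof}

\end{document}
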